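\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\kk}{\mathcal K}
\newcommand{\ff}{\mathcal F}
\newcommand{\dd}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Affine motion of stellar systems]{Smooth quasi-periodic and almost periodic motion of 3D stellar systems\\ surrounded by vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, nonnegative, compactly supported solutions of the 3D gravitational Vlasov--Poisson system whose density is quasi-periodic in time, with any prescribed finite set of frequencies. Every trigonometric polynomial curve in $\rr^3$ is the exact trajectory of the nucleus of such a solution. We obtain invariant tori of every finite dimension, carrying solutions which are not steady in any rigidly moving frame. These tori converge in $C^\infty$ to a spherical equilibrium as their amplitude tends to zero. There are also infinite-dimensional invariant tori of smooth bounded solutions with finite mass and energy. The solutions are assembled from layers in which the force is linear, so that the motion is affine and the system reduces to ordinary differential equations.
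\end{abstract}

\maketitle

\section{Introduction}

An isolated stellar system is described by a distribution function $f(t,x,v)\ge0$ on $\rr\times\rr^3\times\rr^3$ which solves the gravitational Vlasov--Poisson system
\begin{gather}
\label{vlasov}
\partial_tf+v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf=0,\\
\label{poisson}
\Delta\Phi=\rho=\int f\,dv,\qquad \lim_{|x|\to\infty}\nabla\Phi=0.
\end{gather}
Stars of different energies generally have different periods, and the resulting phase mixing tends to damp oscillations of the density. We ask which motions of the density can nevertheless persist for all time when $f$ is smooth. In particular, does the system have smooth quasi-periodic solutions other than equilibria in rigid motion, and with which frequencies?

We shall show that there is no restriction on the frequencies. Given any $\omega_1>\dots>\omega_N>0$, Theorem \ref{main} provides a $6N$-dimensional invariant manifold of smooth, compactly supported distribution functions on which the flow is that of the oscillators
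\[
\xi_k''=-\omega_k^2\xi_k,\qquad \xi_k\in\rr^3,\quad k=1,\dots,N.
\]
Each solution contains a small equilibrium, its \emph{nucleus}, which travels without deformation along the curve $\xi_1(t)+\dots+\xi_N(t)$. The amplitudes may be prescribed as well. Thus the nucleus of an isolated system can follow any trigonometric polynomial exactly, and any almost periodic curve to arbitrary accuracy for all time (Corollary \ref{curves}). The manifold contains invariant $N$-tori which accumulate in $C^\infty$ at a spherical equilibrium (Corollary \ref{tori}). Near this equilibrium, therefore, nonlinear Landau damping fails in every Sobolev norm. If the spatial support is allowed to be unbounded, there may be infinitely many frequencies (Theorem \ref{ap}).

The method shares its use of a linear force with the study of affine motion by Sideris \cite{Sid}. He chooses the profile of a fluid so that the force is linear in position, and the equations of motion then reduce exactly to ODEs for an affine map. For gravity, a linear force requires constant density. We impose this only within a thin spherical layer, where it can be combined with a smooth distribution function. Every particle of the layer then moves affinely with the same period, and everything inside the layer can be translated along one of these orbits while everything outside remains at rest.

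The difficulty is to join the moving interior to the fixed exterior without changing the density of the layer. We do so with an explicit superposition of the intermediate translations, see \eqref{host}. The resulting oscillation leaves the exterior field exactly Keplerian. The whole system can therefore serve as the interior of another layer, with another frequency.

Whether a stellar system can sustain undamped oscillations is a classical question, see Binney and Tremaine \cite[\S5.5.3]{BT}. Kurth \cite{Kurth} found a homogeneous ball which pulsates periodically, and related homogeneous models were studied by Sridhar and Nityananda \cite{SN}. The distribution function of Kurth's solution is unbounded. Had\v zi\'c, Rein, and Straub \cite{HRS} draw attention to this defect, and they remark that they know no other periodic pulsating solution. Oscillations of more regular models were found numerically by Louis and Gerhard \cite{LG} and by Ramming and Rein \cite{RR}. The linearized problem is treated in \cite{Mathur,HRS,Kunze}. Campos, del Pino, and Dolbeault \cite{CPD} constructed relative equilibria, which are periodic but steady in a rotating frame. Franzoi and Roulley \cite{FR} have recently studied quasi-periodic electron layers in the electrostatic problem. We know of no published smooth solution of \eqref{vlasov}, \eqref{poisson} with finite mass whose density is periodic or quasi-periodic and does not move rigidly.

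Several ingredients have earlier sources. Invariance under translation along the orbits of an oscillator is the harmonic potential theorem of Kohn and Dobson \cite{Kohn,Dobson}. Replacing a homogeneous ball by a concentrated body of the same mass goes back to Einstein and Straus \cite{ES}, and static shells were constructed by Rein \cite{Rein}. Read et al.\ \cite{Read} argued, from analytic calculations and simulations, that a satellite in a core of constant density ceases to feel dynamical friction. Theorem \ref{step} gives exact self-consistent solutions with this property. The interpolation in \eqref{host} is in the spirit of Moser \cite{Moser}. For the incompressible Euler equations, quasi-periodic and almost periodic solutions were obtained by transporting localized equilibria in \cite{CF,EPT,FM}. That device does not apply directly here, since gravity has long range and particles with different velocities pass through the same point.

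Our oscillating solutions are not spherically symmetric. We make no claim about smooth radial pulsations, nor about the stability of the solutions constructed below.

\section{Notation}

Points of phase space are written $z=(x,v)$ and $\zeta=(\xi,\nu)$, and $\zeta\cdot z=\xi\cdot x+\nu\cdot v$. We put
\[
r=|x|,\qquad L=|x\times v|,\qquad |\zeta|_\omega=(|\xi|^2+\omega^{-2}|\nu|^2)^{1/2}.
\]
The density and the Newtonian field of a function $f$ are
\[
\rho[f]=\int f\,dv,\qquad \nabla\Phi[f](x)=\frac1{4\pi}\int\frac{x-y}{|x-y|^3}\,\rho[f](y)\,dy.
\]
A \emph{solution} is a nonnegative $f\in C^\infty(\rr\times\rr^6)$, with $\rho[f(t)]\in L^1\cap L^\infty$, which satisfies \eqref{vlasov} with $\nabla\Phi=\nabla\Phi[f]$.

For $M,R>0$, let $\kk(M,R)$ be the set of solutions which have bounded velocity support, are supported in $\{r\le R\}$, and satisfy
\[
\nabla\Phi[f](t,x)=Mx/r^3,\qquad r\ge R,\quad t\in\rr.
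\]
By the multipole expansion, such a solution has mass $4\pi M$, and its center of mass is at the origin. The scaling
\begin{equation}
\label{scaling}
f\mapsto\omega^{-1}R^{-3}f\bigl(\omega t,\,x/R,\,v/(R\omega)\bigr)
\end{equation}
maps $\kk(M,R_0)$ onto $\kk(R^3\omega^2M,RR_0)$.

We write $A\lesssim B$ if $A\le CB$. In Section \ref{layersec}, the constant $C$ is independent of the small parameter $\eta$.

\section{Affine Motion of a Homogeneous Layer}
\label{layersec}

\subsection{Kinematics}

In a region where $\Phi=r^2/2$, the density equals $3$ and particles obey $x''=-x$. An affine motion $x=\xi(t)+A(t)y$ consists of particle paths precisely when
\[
\xi''=-\xi,\qquad A''=-A.
\]
The flow is a group of rotations of $\rr^6$. Hence linear combinations of trajectories are trajectories, and the inner product of any two trajectories is constant in time.

Each orbit is a centered ellipse. If its semi-axes are $\alpha\ge\beta$, then the conserved quantities $E=|z|^2/2$ and $L$ satisfy
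\begin{equation}
\label{axes}
E=\tfrac12(\alpha^2+\beta^2),\qquad L=\alpha\beta,\qquad \alpha^2,\beta^2=E\pm(E^2-L^2)^{1/2}.
\end{equation}
Expanding the square also gives
\begin{equation}
\label{circle}
(r^2-E)^2+(x\cdot v)^2=E^2-L^2.
\end{equation}

The following rule for accelerated frames is immediate from the chain rule.

\begin{lemma}
\label{frame}
Suppose that $f$ satisfies \eqref{vlasov} with the field $\nabla\Phi(t,x)$. For a smooth curve $X(t)$, set $Z=(X,X')$. Then $f(t,z-Z(t))$ satisfies \eqref{vlasov} with the field $\nabla\Phi(t,x-X(t))-X''(t)$.
\end{lemma}

Next, we show that any radial density in an annulus, of either sign, can be carried by nearly circular orbits within that annulus.

\begin{lemma}
\label{abel}
Let $q>1$ and $0<r_1<r_2$. Let $h$ be a smooth radial function with compact support in $\{r_1<r<r_2\}$. There is a function $g\in C_c^\infty(\rr^6)$, depending only on $E=|z|^2/2$ and $L$, such that $\rho[g]=h$ and
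\[
r_1<\beta\le\alpha<r_2,\qquad \alpha/\beta<q,\qquad\text{on }\supp g.
\]
\end{lemma}

\begin{proof}
Put $s=r^2$ and $p(s)=rh(r)/(2\pi)$. By a partition of unity, we may assume that $p$ is supported in an interval $J=[s_1,s_2]\subset(r_1^2,r_2^2)$ with $s_1<s_2<q^2s_1$. Choose a smooth function $b$, supported in $J$, with $\int b=1$, and define
\[
K(s,s')=p(s)b(s')+b(s)p(s')-b(s)b(s')\textstyle\int p.
\]
This kernel is symmetric, it is supported in $J\times J$, and $\int K(s,s')\,ds'=p(s)$.

A smooth function which is even in $\tau$ is a smooth function of $\tau^2$ and the remaining variables \cite{Whitney}. So we may write $K(E+\tau,E-\tau)=k(E,\tau^2)$, with $k$ smooth. For $D\ge0$, set
\[
G(E,D)=-\frac2\pi\int_\rr(\partial_2k)(E,D+y^2)\,dy,
\]
and let $g=G(E,E^2-L^2)$. If $G(E,D)\ne0$, then $E\pm\tau\in J$ for some $\tau\ge D^{1/2}$, whence $E\pm D^{1/2}\in J$. By \eqref{axes}, $\alpha^2,\beta^2\in J$ on $\supp g$. This proves the statement about the support.

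Integration in polar coordinates gives
\[
\int_\rr G(E,\tau^2+y^2)\,dy=-2\int_0^\infty(\partial_2k)(E,\tau^2+u)\,du=2k(E,\tau^2).
\]
For fixed $x$, use $E$ and $y=x\cdot v$ as variables, so that $dv=2\pi r^{-1}dE\,dy$. The constraint $L^2\ge0$ is automatic on the support of $G$. By \eqref{circle},
\[
\rho[g]=\frac{2\pi}r\iint G\bigl(E,(s-E)^2+y^2\bigr)\,dy\,dE
=\frac{4\pi}r\int K(s,2E-s)\,dE=\frac{2\pi}rp(s).
\]
The right-hand side equals $h$.
\end{proof}

\subsection{The Static Layer}

We construct a smooth shell around a central mass, whose density is exactly constant in its middle part.

\begin{lemma}
\label{static}
There are constants $a\ge9$ and $\eta_0\in(0,1/(4a)]$ with the following property. Let $0<\eta\le\eta_0$ and $q=1+\eta$. There exist a smooth radial potential $\Phi_0$ on $\rr^3\setminus\{0\}$, a function $f_0\in C_c^\infty(\rr^6)$ of $E=|v|^2/2+\Phi_0$ and $L$, and numbers
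\[
1-a\eta\le m_-\le1\le m_+\le1+a\eta,
\]
such that:
\begin{enumerate}
\item[(i)] $0\le f_0\lesssim\eta^{-2}$, and $|r-1|\le a\eta$, $|v|\lesssim1$ on $\supp f_0$.
\item[(ii)] $\Delta\Phi_0=\rho[f_0]$ for $x\ne0$. Moreover, $\nabla\Phi_0=m_-x/r^3$ for $r\le1-a\eta$, and $\nabla\Phi_0=m_+x/r^3$ for $r\ge1+a\eta$.
\item[(iii)] $\Phi_0=r^2/2$ for $1\le r\le q^9$, and $f_0>0$ on every orbit in this annulus with $\alpha/\beta<q$.
\item[(iv)] Wherever $f_0\ne0$, we have
\[
\begin{cases}
L<q,&\text{if }r\le1,\\
r^2/q<L<qr^2,&\text{if }1\le r\le q^9,\\
L>q^{17},&\text{if }r\ge q^9.
\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=\eta^2/(2q)$, so that for $\ell>0$,
\begin{equation}
\label{ell}
\frac{(\ell-1)^2}{2\ell}<\kappa\quad\Longleftrightarrow\quad q^{-1}<\ell<q.
\end{equation}
Fix a smooth function $\varphi_*$ which is positive on $(-1,1)$ and zero elsewhere. Put $\varphi(s)=c\,\varphi_*(s/\kappa)$, where $c$ is determined by
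\begin{equation}
\label{normal}
2\pi\int_0^\infty\!\!\int_\rr\ell^{-1/2}\varphi\left(\frac{w^2+(\ell-1)^2}{2\ell}\right)dw\,d\ell=3.
\end{equation}
The argument of $\varphi$ is at most $\kappa/2$ on a set of area $\gtrsim\eta^2$, so $c\lesssim\eta^{-2}$. Choose a smooth function $0\le\chi\le1$, equal to $1$ on $[q^{-1},q^{19}]$ and supported in $[q^{-2},q^{20}]$. Define
\[
F(E,L)=\chi(L)L^{-3/2}\varphi(E/L-1).
\]

At a point of radius $r$ where the potential has the value $u$, the density of $F$ is the smooth function
\[
P(r,u)=\frac{2\pi}{r^2}\iint\chi(L)L^{-1/2}\varphi\left(\frac1L\Bigl(\frac{w^2}2+\frac{L^2}{2r^2}+u\Bigr)-1\right)dw\,dL,
\]
in which $w$ is the radial velocity. The support of $\chi$ has length $\lesssim\eta$. For fixed $L$, the quantity $w^2$ is confined to an interval of length $4\kappa L$, so $w$ is confined to a set of measure $\lesssim\eta$. Therefore $0\le P(r,u)\lesssim r^{-2}$ for all $u$, and the problem
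\[
(r^2\Phi_0')'=r^2P(r,\Phi_0),\qquad\Phi_0(1)=\tfrac12,\quad\Phi_0'(1)=1,
\]
has a unique smooth solution on $(0,\infty)$. Set $f_0=F(E,L)$.

Take $u=r^2/2$ with $1\le r\le q^9$, and substitute $L=r^2\ell$, $w=r\tilde w$. The argument of $\varphi$ becomes $(\tilde w^2+(\ell-1)^2)/(2\ell)$. By \eqref{ell}, the integrand is supported where $q^{-1}\le\ell\le q$, and there $\chi(L)=1$. Thus \eqref{normal} gives $P(r,r^2/2)=3$. By uniqueness, $\Phi_0=r^2/2$ on $[1,q^9]$. On an orbit in this annulus, \eqref{axes} gives
\[
E/L-1=\frac{(\alpha/\beta-1)^2}{2\alpha/\beta}.
\]
With \eqref{ell}, this proves (iii). We have also obtained the middle case of (iv).

Since $(r\Phi_0)''=rP\ge0$, the function $r\Phi_0$ lies above its tangent at $r=1$. That is,
\[
\Phi_0\ge\tfrac32-\tfrac1r,\qquad r>0.
\]
Where $f_0\ne0$, we have $|L-1|\lesssim\eta$ and $L^2/(2r^2)+\Phi_0\le E<(1+\kappa)L$. Completing the square, we find
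\[
\frac12\left(\frac Lr-\frac1L\right)^2\le\kappa L+\left(L+\frac1{2L^2}-\frac32\right)\lesssim\eta^2,
\]
because the last expression in parentheses vanishes to second order at $L=1$. For small $\eta$, it follows that $|r-1|\lesssim\eta$, and then that $|v|\lesssim1$. So $f_0$ is smooth and compactly supported.

The function $m(r)=r^2\Phi_0'(r)$ satisfies $m(1)=1$ and $0\le m'\lesssim1$. It is constant on either side of an interval $|r-1|\lesssim\eta$. This proves (i) and (ii), once $a$ is chosen large and $\eta_0$ small. In particular, $m>0$.

For the remaining cases of (iv), consider $V(r)=L^2/(2r^2)+\Phi_0(r)$, for which $r^3V'=rm(r)-L^2$. If $L\ge q$, then $V$ is decreasing on $(0,1]$. So for $r\le1$, \eqref{ell} gives
\[
E\ge V(1)=L\left(1+\frac{(L-1)^2}{2L}\right)\ge(1+\kappa)L,
\]
and $f_0=0$. If $L\le q^{17}$, then $V$ is increasing on $[q^9,\infty)$, since $rm(r)\ge q^{36}$ there. Using \eqref{ell} with $\ell=L/q^{18}$, we get $E\ge V(q^9)\ge(1+\kappa)L$ for $r\ge q^9$, and again $f_0=0$.
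\end{proof}

\subsection{The Displaced Layer}

We now move the inner part of the shell, together with the central mass, and keep the outer part fixed.

\begin{lemma}
\label{moving}
For $0<\eta\le\eta_0$, there exist $\eps(\eta)\in(0,\eta)$ and a smooth function $H(\zeta;z)$, defined for $|\zeta|\le\eps(\eta)$, with $H(0;\cdot)=f_0$ and the following properties.
\begin{enumerate}
\item[(i)] $0\le H\lesssim\eta^{-2}$, and $H=f_0$ for $r\ge q^7$. On the support of $H(\zeta;\cdot)$,
\[
|x-\xi|\ge1-a\eta,\qquad r\le1+a\eta,\qquad|v|\lesssim1.
\]
\item[(ii)] In the cavity $|x-\xi|\le1-a\eta$, the field of $H$ is uniform: $\nabla\Phi[H]=\xi$.
\item[(iii)] The field
\begin{equation}
\label{total}
\nabla\Phi[H]+m_-\frac{x-\xi}{|x-\xi|^3}
\end{equation}
equals $m_+x/r^3$ for $r\ge1+a\eta$.
\item[(iv)] If $\xi''=-\xi$ and $\zeta=(\xi,\xi')$, then $H(\zeta(t);z)$ satisfies \eqref{vlasov} with the field \eqref{total}.
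\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $0\le\psi\le1$ with $\psi(L)=1$ for $L\le q^8$ and $\psi(L)=0$ for $L\ge q^{10}$. Split
\[
f_0=f_1+f_2,\qquad f_1=\psi(L)f_0.
\]
Both parts are steady in the potential $\Phi_0$. By Lemma \ref{static}(iv),
\begin{equation}
\label{split}
\supp f_1\subset\{r\le q^{11/2}\},\qquad\supp f_2\subset\{r\ge q^{7/2}\}.
\end{equation}
In particular, $\rho[f_1]=3$ for $1\le r\le q^{7/2}$. Let $\sigma$ be the smooth radial function equal to $3$ for $r\le1$ and to $\rho[f_1]$ for $r\ge1$. Then $\nabla\sigma=h(x)x$, where $h$ is smooth, radial, and compactly supported in $\{q^3<r<q^6\}$. Let $g$ be the function given by Lemma \ref{abel} for this $h$ and this annulus. Define
\begin{equation}
\label{host}
H(\zeta;z)=f_1(z-\zeta)+f_2(z)+\int_0^1\zeta\cdot(z-s\zeta)\;g(z-s\zeta)\,ds.
\end{equation}

By Lemma \ref{static}(iii), $f_0$ has a positive lower bound on a compact neighborhood of $\supp g$. For small $\zeta$, the integral in \eqref{host} is supported in that neighborhood, and it tends to zero uniformly as $\zeta\to0$. The first two terms are nonnegative, and their sum tends uniformly to $f_0$. So $0\le H\le2\sup f_0$ if $\eps(\eta)$ is small enough. The rest of (i) follows from \eqref{split} and $|\zeta|<\eta$.

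We next compute the density. Since $g$ is even in $v$, the density of the integral in \eqref{host} is
\[
\int_0^1\xi\cdot(x-s\xi)\,h(x-s\xi)\,ds=\int_0^1\xi\cdot\nabla\sigma(x-s\xi)\,ds=\sigma(x)-\sigma(x-\xi).
\]
Consequently,
\begin{equation}
\label{density}
\rho[H](x)=(\rho[f_2]+\sigma)(x)+(\rho[f_1]-\sigma)(x-\xi).
\end{equation}

Let $\bar\Phi=r^2/2$ for $r\le q^9$ and $\bar\Phi=\Phi_0$ for $r\ge1$. These definitions agree on the overlap. Put $W=\Phi_0-\bar\Phi$, which vanishes for $r\ge1$. Then
\[
\Delta\bar\Phi=\rho[f_2]+\sigma,\qquad\Delta(W+m_-/r)=\rho[f_1]-\sigma,
\]
where $W+m_-/r$ is smooth at the origin by Lemma \ref{static}(ii). The gradients of $\bar\Phi$ and $W+m_-/r$ vanish at infinity. Thus, by \eqref{density}, the field \eqref{total} is the gradient of
\begin{equation}
\label{potential}
\Phi(x)=\bar\Phi(x)+W(x-\xi).
\end{equation}
Statement (iii) follows at once. Writing $y=x-\xi$, we also obtain
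\begin{equation}
\label{inner}
\nabla\Phi(x)=x+\nabla W(y)=\xi+\nabla\Phi_0(y),\qquad|y|\le q^8.
\end{equation}
In the cavity, $\nabla\Phi_0(y)=m_-y/|y|^3$, and this proves (ii).

For (iv), we check the three terms of \eqref{host} separately. The first satisfies \eqref{vlasov} by \eqref{split}, \eqref{inner}, and Lemma \ref{frame}, since $\xi=-\xi''$. Near the support of the second term, $W(x-\xi)=0$ and $\Phi=\Phi_0$, so this term is steady. The third term is supported where $|x-\xi|>1$ and $r<q^9$, and there $\Phi=r^2/2$. If $z(t)$ is a trajectory of this oscillator, then so is $z(t)-s\zeta(t)$. Hence both $g(z-s\zeta)$ and $\zeta\cdot(z-s\zeta)$ are constant along $z(t)$, and the third term satisfies \eqref{vlasov} as well.
\end{proof}

For $R,\omega>0$, define the rescaled layer
\[
H_{\eta,R,\omega}(\zeta;z)=\omega^{-1}R^{-3}H\left(\frac\xi R,\frac\nu{R\omega};\frac xR,\frac v{R\omega}\right),\qquad|\zeta|_\omega\le\eps(\eta)R.
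\]
Its field in the cavity $|x-\xi|\le(1-a\eta)R$ is $\omega^2\xi$. We can now replace the central mass by a solution.

\begin{theorem}
\label{step}
Let $0<\eta\le\eta_0$ and $R,\omega>0$. Suppose that
\[
f\in\kk\bigl(m_-R^3\omega^2,\,(1-2a\eta)R\bigr).
\]
Let $\xi''=-\omega^2\xi$ and $\zeta=(\xi,\xi')$, with $|\zeta(0)|_\omega\le\eps(\eta)R$. Then
\[
\tilde f(t,z)=f(t,z-\zeta(t))+H_{\eta,R,\omega}(\zeta(t);z)
\]
belongs to $\kk\bigl(m_+R^3\omega^2,\,(1+a\eta)R\bigr)$.
\end{theorem}

\begin{proof}
The quantity $|\zeta(t)|_\omega$ is constant, so $\tilde f$ is well-defined. By \eqref{scaling}, we may take $R=\omega=1$.

The first term of $\tilde f$ is supported inside the cavity, where
\[
\nabla\Phi[\tilde f]=\nabla\Phi[f](t,x-\xi)+\xi,
\]
by Lemma \ref{moving}(ii). Since $\xi=-\xi''$, this term satisfies \eqref{vlasov} by Lemma \ref{frame}.

For $|x-\xi|\ge1-2a\eta$, the field of the first term is that of the mass $m_-$ at $\xi$. Thus $\nabla\Phi[\tilde f]$ is given there by \eqref{total}. By Lemma \ref{moving}(iv), the second term satisfies \eqref{vlasov}. The support and the exterior field of $\tilde f$ are given by Lemma \ref{moving}(i) and (iii).
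\end{proof}

\begin{remark}
The interior $f$ need not be steady, and its mass is larger than that of the layer when $\eta$ is small. It loses no energy to the layer. The same proof applies when $f$ is replaced by a point mass.
\end{remark}

\section{Existence of Quasi-Periodic Solutions}

To start the iteration, we need one smooth equilibrium. This is standard, and we include the short argument.

\begin{lemma}
\label{seed}
For all $M,\delta>0$, the set $\kk(M,\delta)$ contains a time-independent, spherically symmetric solution.
\end{lemma}

\begin{proof}
Let $F$ be smooth and nonincreasing, with $F=1$ on $(-\infty,-1]$ and $F=0$ on $[0,\infty)$. The smooth function $Q(u)=\int F(|v|^2/2-u)\,dv$ satisfies
\[
c(u-1)_+^{3/2}\le Q(u)\le cu_+^{3/2},\qquad c=\tfrac{4\pi}32^{3/2}.
\]
Let $u$ be the regular radial solution of $\Delta u=-Q(u)$ with $u(0)=Y>0$. It is smooth and nonincreasing.

As $Y\to\infty$, the functions $Y^{-1}u(Y^{-1/4}r)$ converge locally uniformly to the radial solution of $\Delta U=-cU_+^{3/2}$, $U(0)=1$. This Lane--Emden function crosses zero at a finite radius \cite[Ch.~IV]{Chandra}. So for large $Y$, $u$ is negative outside a ball. Then $F(|v|^2/2-u)$ is a smooth, compactly supported, spherical equilibrium, with $\Phi=-u$. Its exterior field is Keplerian by Newton's theorem. The scaling \eqref{scaling} adjusts its mass and radius independently.
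\end{proof}

\begin{theorem}
\label{main}
Let $\omega_1>\dots>\omega_N>0$ and $\varrho,\delta>0$ be arbitrary, and set
\[
\dd=\{(\zeta_1,\dots,\zeta_N)\in(\rr^6)^N:|\zeta_k|_{\omega_k}<\varrho,\ k=1,\dots,N\}.
\]
There exist a spherical equilibrium $f_c\ne0$, supported in $\{r\le\delta\}$, and a smooth function $\ff:\dd\times\rr^6\to[0,\infty)$, supported in a fixed compact set of $z$, with the following properties.
\begin{enumerate}
\item[(i)] If $\xi_k''=-\omega_k^2\xi_k$ and $\zeta_k=(\xi_k,\xi_k')$, with initial data in $\dd$, then
\[
f(t,z)=\ff(\zeta_1(t),\dots,\zeta_N(t);z)
\]
is a solution. The equilibrium $\ff(0;\cdot)$ is spherically symmetric.
\item[(ii)] $\ff=f_c(z-\zeta_1-\dots-\zeta_N)$ for $|x-\xi_1-\dots-\xi_N|\le2\delta$.
\item[(iii)] There are constants $s_k,c_k>0$ such that, throughout $\dd$,
\[
\xi_k+\dots+\xi_N=c_k\int_{r<s_k}x\,\rho[\ff]\,dx,\qquad k=1,\dots,N.
\]
\item[(iv)] The convex hull of $\supp\rho[\ff]$ is a fixed ball centered at the origin.
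\end{enumerate}
\end{theorem}

\begin{proof}
Since the frequencies are strictly decreasing, we can choose $\eta_k\in(0,\eta_0]$ so small that
\begin{equation}
\label{gap}
\frac{1+a\eta_{k-1}}{1-2a\eta_k}\le\left(\frac{\omega_{k-1}}{\omega_k}\right)^{2/3},\qquad k\ge2.
\end{equation}
Given $M_0>0$, define $R_k$ and $M_k$ recursively by
\begin{equation}
\label{recursion}
m_-(\eta_k)R_k^3\omega_k^2=M_{k-1},\qquad M_k=m_+(\eta_k)R_k^3\omega_k^2.
\end{equation}
As $m_-\le1\le m_+$, the sequence $R_k^3\omega_k^2$ is nondecreasing. So \eqref{gap} gives
\begin{equation}
\label{nested}
(1+a\eta_{k-1})R_{k-1}\le(1-2a\eta_k)R_k.
\end{equation}

We shall restrict the amplitudes to $|\zeta_k|_{\omega_k}<\varrho_k$, where
\begin{equation}
\label{amplitude}
\varrho_k\le\eps(\eta_k)R_k,\qquad\sum_{j\ge k}\varrho_j<\tfrac12a\eta_kR_k.
\end{equation}
Every $R_k$ is proportional to $M_0^{1/3}$. By taking $M_0$ large, we can therefore arrange that \eqref{amplitude} holds with $\varrho_k=\varrho$, and also that $2\delta\le(1-2a\eta_1)R_1$.

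Let $f^0=f_c\in\kk(M_0,\delta)$ be given by Lemma \ref{seed}, and write $H_k=H_{\eta_k,R_k,\omega_k}$. Define
\[
f^k(t,z)=f^{k-1}(t,z-\zeta_k(t))+H_k(\zeta_k(t);z).
\]
By \eqref{recursion}, \eqref{nested}, and \eqref{amplitude}, Theorem \ref{step} applies at each step. It shows that $f^k\in\kk(M_k,(1+a\eta_k)R_k)$. With
\[
Z_k=\sum_{j\ge k}\zeta_j,\qquad X_k=\sum_{j\ge k}\xi_j,
\]
the solution $f^N$ is obtained by evaluating
\begin{equation}
\label{formula}
\ff=f_c(z-Z_1)+\sum_kH_k(\zeta_k;z-Z_{k+1})
\end{equation}
along the trajectory. This proves (i). The $k^{\rm th}$ layer in \eqref{formula} is supported where
\begin{equation}
\label{location}
|x-X_k|\ge(1-a\eta_k)R_k,\qquad|x-X_{k+1}|\le(1+a\eta_k)R_k.
\end{equation}
By \eqref{nested}, it lies inside the cavity of the next layer, and (ii) follows.

Set $s_k=(1-\frac32a\eta_k)R_k$. This sequence is increasing, by \eqref{nested}. Since $|X_j|<\frac12a\eta_jR_j$, the layers with $j\ge k$ lie in $\{r>s_k\}$, while the translate of $f^{k-1}$ by $Z_k$ lies in $\{r<s_k\}$. That translate has mass $4\pi M_{k-1}$ and center of mass $X_k$. Thus (iii) holds with $c_k=(4\pi M_{k-1})^{-1}$.

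Finally, by Lemma \ref{moving}(i), the density in $\{r\ge(1+\eta_N)^7R_N\}$ is radial and independent of the $\zeta_k$. It is not identically zero there, by Lemma \ref{static}(iii). This proves (iv).
\end{proof}

\begin{corollary}
\label{curves}
Let $\delta>0$, and let
\[
X(t)=A_0+\sum_{k=1}^N(A_k\cos\omega_kt+B_k\sin\omega_kt),\qquad A_k,B_k\in\rr^3,
\]
be any trigonometric polynomial. There exist a spherical equilibrium $f_c\ne0$, supported in $\{r\le\delta\}$, and a quasi-periodic solution $f$, supported in a fixed compact subset of $\rr^6$, such that
\[
f(t,x,v)=f_c(x-X(t),v-X'(t)),\qquad|x-X(t)|\le2\delta,\quad t\in\rr.
\]
\end{corollary}

\begin{proof}
We may assume that the frequencies are positive and strictly decreasing and, after a translation, that $A_0=0$. Apply Theorem \ref{main} with $\varrho^2>\max_k(|A_k|^2+|B_k|^2)$.
\end{proof}

\begin{remark}
Every Bohr almost periodic curve is a uniform limit on $\rr$ of trigonometric polynomials, and so it can be followed by a nucleus to within any given distance for all time. The same holds for any continuous curve on a compact time interval. The solution, and its mass, depend on the accuracy required.
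\end{remark}

\begin{corollary}
\label{tori}
Let $\omega=(\omega_1,\dots,\omega_N)$ have distinct positive components. There is a smooth function $\ff_\tau(\theta;z)\ge0$ of $(\tau,\theta,z)\in[0,1]\times\TT^N\times\rr^6$, with compact support, such that $\ff_\tau(\theta+\omega t;z)$ is a solution for all $\tau$ and $\theta$. The function $\ff_0$ is a spherical equilibrium, independent of $\theta$. For $\tau>0$, the map $\theta\mapsto\rho[\ff_\tau(\theta)]$ is an embedding of $\TT^N$, and none of these solutions has a density which moves rigidly.
\end{corollary}

\begin{proof}
Order the frequencies, and apply Theorem \ref{main} with $\varrho=3$ and
\[
\xi_k=\tau(2\cos\theta_k,\sin\theta_k,0),\qquad\nu_k=\omega_k\,\partial\xi_k/\partial\theta_k.
\]
By (iii), each $\xi_k$ is a continuous linear function of the density. For $\tau>0$, the map $\theta\mapsto(\xi_1,\dots,\xi_N)$ is an embedding, and hence so is $\theta\mapsto\rho$.

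Suppose that for every $t$, the density $\rho(t)$ is the image of $\rho(0)$ under an isometry. By (iv), these isometries fix the origin. Then (iii) shows that $|\xi_N(t)|$ is constant, which is false.
\end{proof}

\begin{remark}
As $\tau\to0$, these solutions converge to $\ff_0$ in every $C^k$ norm, uniformly in time, and their supports stay in a fixed compact set. Their densities are recurrent and not constant, so they have no limit as $t\to\infty$, even in the weak sense. No smallness or Sobolev regularity assumption on a perturbation of $\ff_0$ can therefore guarantee that the density relaxes to a steady one.
\end{remark}

\section{Existence of Almost Periodic Solutions}

Since the layers can be made thin, infinitely many of them can be used while the total mass remains finite. We give $\TT^\infty$ the product topology.

\begin{theorem}
\label{ap}
Let $\omega=(\omega_k)_{k\ge1}$ satisfy $0<\omega_{k+1}\le\omega_k/2$. There is a continuous map $\ff:\TT^\infty\to L^1(\rr^6)$ such that $\theta\mapsto\rho[\ff(\theta)]$ is injective and, for every $\theta$,
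\[
f(t)=\ff(\theta+\omega t)
\]
is a smooth bounded solution with finite mass, finite energy, and bounded velocity support.
\end{theorem}

\begin{proof}
In this proof, implied constants are independent of $k$. Take $\eta_k=\eta_*k^{-2}$, with $\eta_*$ so small that \eqref{gap} holds. Let $M_0=1$, and define $R_k$ and $M_k$ by \eqref{recursion}. Since
\[
M_k\le\prod_{j\ge1}\frac{1+a\eta_j}{1-a\eta_j}<\infty,
\]
the quantities $R_k^3\omega_k^2$ are bounded above and below, and $R_k\to\infty$. Lemma \ref{moving}(i) gives
\[
\sup H_k\lesssim\eta_k^{-2}\omega_k^{-1}R_k^{-3}\lesssim k^4\omega_k\lesssim1,
\]
and $|v|\lesssim R_k\omega_k\lesssim1$ on the support of $H_k$.

Choose $f_c\in\kk(1,(1-2a\eta_1)R_1)$ by Lemma \ref{seed}. The numbers
\[
\varrho_j=2^{-j-1}\min_{k\le j}\eps(\eta_k)R_k
\]
are summable and satisfy \eqref{amplitude}. Put
\[
\xi_k=\tfrac12\varrho_k(\cos\theta_k,\sin\theta_k,0),\qquad\nu_k=\omega_k\,\partial\xi_k/\partial\theta_k,
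\]
and define $\ff(\theta)$ by the infinite series \eqref{formula}.

Each $Z_k$ is continuous on $\TT^\infty$ and smooth along $\theta+\omega t$, because the $\varrho_j$ are summable and the $\omega_j$ are bounded. By \eqref{nested} and \eqref{location}, the terms of \eqref{formula} have disjoint supports, and the series is locally finite. So $f$ is smooth and bounded, and its velocity support is bounded. The $k^{\rm th}$ layer has mass $4\pi(M_k-M_{k-1})$. The series therefore converges in $L^1$, uniformly in $\theta$, and $\ff$ is continuous. It follows also that $\rho\in L^1\cap L^\infty$ and that the kinetic and potential energies are finite.

To verify the equations, fix $n$ and consider the cavity of layer $n+1$. There, $f=f^n(t,z-Z_{n+1}(t))$, where $f^n$ is the solution with $n$ layers from the proof of Theorem \ref{main}. This cavity lies inside the cavity of every layer with $k>n$. By Lemma \ref{moving}(ii), those layers produce in it the uniform field
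\[
\sum_{k>n}\omega_k^2\xi_k=-X_{n+1}''.
\]
By Lemma \ref{frame}, $f$ satisfies \eqref{vlasov} in this cavity, with the field $\nabla\Phi[f]$. The cavities exhaust $\rr^3$, so $f$ is a solution.

The proof of Theorem \ref{main}(iii) applies without change. Thus $\rho[\ff(\theta)]$ determines every $X_k$, hence every $\xi_k=X_k-X_{k+1}$, and hence $\theta$.
\end{proof}

\begin{remark}
If the $\omega_k$ are rationally independent, then by Kronecker's theorem each of these solutions is dense in the infinite-dimensional torus $\ff(\TT^\infty)$. Its density is almost periodic and is not quasi-periodic.
\end{remark}

\end{document}
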